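\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\newenvironment{proofclaim}{\noindent\emph{Proof.}}{\hfill$\diamond$\par\medskip}

\newcommand{\C}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\err}{\operatorname{err}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Noisy clique-width: an approximation meta-theorem\\ for editing problems on dense instances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a meta-theorem on the approximability of editing problems. For every hereditary class $\C$ of graphs that is well-quasi-ordered with two labels, the minimum number of edge additions and deletions that turn a graph into a member of $\C$ can be approximated within $O(\log^{3/2}n)$ in randomized quasi-polynomial time. This covers cographs and all their hereditary subclasses, as well as all hereditary classes of bounded modular-width, shrub-depth or lettericity. The proof combines two results, which also hold for tournaments and other binary structures. The first is a noise-tolerant version of the Oum--Seymour theorem: given a graph within $k$ edits of clique-width $w$, we find in randomized polynomial time, for fixed $w$, a graph of bounded clique-width within $O(k\log^{3/2}n)$ edits. The second is a quasi-polynomial approximation scheme for editing into $\C$ when the input has bounded clique-width. Finally, we show that well-quasi-ordering cannot be replaced by its two main consequences. There is a class of coloured digraphs with bounded clique-width and finitely many obstructions for which editing is NP-hard to approximate within $n^{1-\epsilon}$.
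\end{abstract}

\section{Introduction}

In an editing problem on \emph{dense} instances, every tuple of vertices carries a value, and one changes as few values as possible to reach a consistent instance. Paul, Perez and Thomass\'e~\cite{PPT} observed that several such problems can be kernelized by a single technique, Conflict Packing. In each of them, the consistent instances are described by an ordering or a tree and are characterized by small obstructions. They asked whether a general framework lies behind these examples, and they raised questions about their approximability.

In this paper we give such a framework for approximation, for constraints of arity two. We consider two problems.
\begin{itemize}
\item \textsc{$\C$-Editing}: given a graph $G$, find a graph $H$ of the class $\C$, on the same vertices, that differs from $G$ on as few pairs as possible. We denote the number of such pairs by $\dist(G,H)$ and its minimum by $\dist(G,\C)$.
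\item \textsc{Clique-Width Editing}: the same problem for the class of graphs of clique-width at most $w$. Here we allow the output to have a larger clique-width, bounded in terms of $w$.
\end{itemize}

A class of graphs is \emph{$2$-well-quasi-ordered} ($2$-wqo) if its members, with vertices labelled arbitrarily by two labels, contain no infinite antichain for label-preserving induced embeddings. This condition turns out to force both features noticed in~\cite{PPT}. A hereditary $2$-wqo class has finitely many obstructions~\cite{Pou72,DRT10}. It also has bounded clique-width, as conjectured by Daligault, Rao and Thomass\'e~\cite{DRT10} and recently proved by Duron, M\"ahlmann and Toru\'nczyk~\cite{DMT26}. Examples include cluster graphs, threshold graphs, chain graphs, trivially perfect graphs, cographs, and the hereditary classes of bounded tree-depth, shrub-depth, modular-width or lettericity.

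\paragraph{Known results.}
Multiplicative guarantees for dense editing have been obtained one problem at a time. \textsc{Feedback Arc Set in Tournaments} has a PTAS~\cite{KS07}. \textsc{Cluster Editing} has constant-factor approximations and is APX-hard~\cite{ACN08,CGW05}. \textsc{Cograph Editing} has been attacked with exact and heuristic algorithms~\cite{WLB17}, and we know of no published polylogarithmic guarantee for it. For the related deletion and completion problems, a single forbidden induced subgraph can already exclude any ratio polynomial in the optimum~\cite{BCKP18}.

General theorems exist for sparse targets. Vertex deletion to bounded treewidth has a constant-factor approximation~\cite{FLMS12}. For edge deletion, Bansal, Reichman and Umboh~\cite{BRU17} gave a polylogarithmic approximation that relaxes the width, and W{\l}odarczyk~\cite{Wlo25} later obtained a constant ratio. Such results allow algorithms for a structured class to be run on noisy inputs~\cite{DGK18}. On the dense side, Oum and Seymour~\cite{OS06} showed how to decompose a graph of bounded clique-width in the absence of noise, and Agrawal et al.~\cite{ALMSZ} gave a polylogarithmic approximation for vertex deletion to rank-width one. We are not aware of an earlier polylogarithmic approximation for \textsc{Clique-Width Editing}, even with relaxed width. One difficulty is that a wrong deletion never increases treewidth, whereas a wrong edit can increase clique-width.

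\paragraph{Contributions.}
We state our results for binary \emph{structures}, which include graphs, tournaments and bipartite tournaments. Their \emph{width}, defined in Section~\ref{sec:width}, is within a factor two of clique-width in the case of graphs. Let $\mathcal{W}_w$ be the class of structures of width at most $w$. We call a class \emph{tame} if it is hereditary, has bounded width, and is well-quasi-ordered with any finite set of labels. By~\cite{DMT26} and the work of Dumas and Lopez~\cite{DL26}, \emph{every hereditary $2$-wqo class of graphs is tame}. The algorithms below are randomized and meet their guarantees with high probability.

\begin{theorem}\label{thm:main}
For every tame class $\C$, \textsc{$\C$-Editing} admits an $O(\log^{3/2}n)$-approximation algorithm running in time $2^{(\log n)^{O(1)}}$. In particular this holds for every hereditary $2$-wqo class of graphs.
\end{theorem}

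The constant in the ratio does not depend on $\C$. The algorithm first moves the input into a class of bounded width (Section~\ref{sec:width}), and then edits the result into $\C$ (Sections~\ref{sec:cut} and~\ref{sec:algo}).

\begin{theorem}\label{thm:width}
For every $w$ there are an integer $w'$ and a polynomial-time algorithm that, given a structure $G$, computes a structure $G'$ with
$$\dist(G,G')=O(\log^{3/2}n)\cdot\dist(G,\mathcal{W}_w),$$
together with a decomposition of $G'$ of width at most $w'$ and depth $O(\log n)$.
\end{theorem}

\begin{theorem}\label{thm:scheme}
For every tame class $\C$ and every $w$, \textsc{$\C$-Editing} on inputs of width at most $w$ admits a $(1+\epsilon)$-approximation algorithm running in time $2^{((\log n)/\epsilon)^{O(1)}}$, for $0<\epsilon\le1$.
\end{theorem}

The heart of Theorem~\ref{thm:scheme} is a packing argument. If a part of a solution contains many disjoint subsets, each showing all the small patterns of that part, then the part can be rearranged without creating an obstruction. Otherwise, a maximal packing of such subsets cuts it into few simpler parts. In Section~\ref{sec:hard} we prove that a tree structure and small obstructions are not enough by themselves.

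\begin{theorem}\label{thm:hard}
There is a hereditary class $\mathcal{B}$ of vertex-coloured digraphs, of width at most $5$ and with obstructions of size at most $5$, such that for every $\epsilon>0$ it is NP-hard to approximate \textsc{$\mathcal{B}$-Editing} within $n^{1-\epsilon}$.
\end{theorem}

\section{Polylogarithmic approximation for \textsc{Clique-Width Editing}}
\label{sec:width}

Fix a finite set of colours and a finite alphabet $\Sigma$, with $|\Sigma|\ge2$, equipped with an involution $\sigma\mapsto\bar\sigma$. A \emph{structure} $G$ on a finite set $V$ gives a colour to every vertex and a value $G(u,v)\in\Sigma$ to every ordered pair of distinct vertices, with $G(v,u)=\overline{G(u,v)}$. Colours are never edited. For two structures on the same coloured set, $\dist$ counts the unordered pairs on which they differ. We write $G[U]$ for the substructure induced by $U$, and $[P]$ for the indicator of a statement $P$. Inputs have $n=|V|\ge4$ vertices, and logarithms are in base two.

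The \emph{row} of a vertex $v$ on a set $Y\not\ni v$ is the vector $(G(v,y))_{y\in Y}$. A \emph{decomposition} of $G$ is a rooted binary tree with leaf set $V$. We denote by $V_t$ the set of leaves below a node $t$. The decomposition has \emph{width} at most $w$ if, for every $t$, the vertices of $V_t$ have at most $w$ distinct rows on $V\setminus V_t$. The width of $G$ is the least width of a decomposition. For graphs this parameter is known as module-width, and a graph of width $w$ has clique-width between $w$ and $2w$~\cite{Rao08}.

\begin{observation}\label{obs:rows}
Suppose that the vertices of $X$ have at most $w$ rows on $V\setminus X$. Then the vertices of $V\setminus X$ have at most $|\Sigma|^w$ rows on $X$. For $x\in X$ and $y\notin X$, the value $G(x,y)$ is determined by these rows of $x$ and $y$.
\end{observation}

We use the following algorithm for directed balanced separators.

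\begin{theorem}[\cite{ACMM05}]\label{thm:acmm}
There are a constant $\gamma>0$ and a randomized polynomial-time algorithm that, given a digraph on $m\ge2$ vertices, partitions them into sets $X_1,X_2$ of size at least $\gamma m$ with the following property. With high probability, the number of arcs from $X_1$ to $X_2$ is $O(\sqrt{\log m})$ times the minimum over all partitions into two sets of size at least $m/3$.
\end{theorem}

We call this algorithm polynomially many times. By repetition, with high probability no call fails, so we analyse it as if it never did.

\subsection{Tasks and splits}

In the rest of this section, $G$ is the input and $G^*\in\mathcal{W}_w$ is a closest structure. A pair is \emph{noisy} if $G$ and $G^*$ differ on it. As in the algorithms of~\cite{RS95,OS06}, we split the vertex set recursively while keeping a bounded interface with the outside. Our interface consists of actual vertices of $G$, sampled at random and weighted. Thus every subproblem reads the original input, and our own edits never become noise for later steps.

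\begin{definition}[Task]
A \emph{task} $(X,R,\omega)$ consists of disjoint sets $X,R\subseteq V$ and positive integer weights $\omega(r)$, $r\in R$. Its \emph{pairs} are the pairs inside $X$, of weight $1$, and the pairs $xr$ with $x\in X$ and $r\in R$, of weight $\omega(r)$. An \emph{assignment} $A$ gives values to these pairs, and $\err(A)$ is the total weight of those on which $A$ differs from $G$. The \emph{potential} of the task is
$$\kappa=4\,|\{\text{noisy pairs inside }X\}|+\sum_{x\in X,\ r\in R}\omega(r)\,[xr\text{ is noisy}].$$
\end{definition}

\begin{definition}[Split]
A \emph{split} of a task, with finite label set $I$, consists of partitions $X=X_1\uplus X_2$ and $R=R_0\uplus R_1\uplus R_2$ into possibly empty parts, a labelling $a:S_1\cup S_2\to I$ where $S_i=X_i\cup R_i$, and a table $f:I^2\to\Sigma$. A pair $(u,v)\in S_1\times S_2$ is \emph{crossing} if it is a pair of the task. Its \emph{predicted value} is $F(u,v)=f(a(u),a(v))$. The \emph{cost} of the split is the total weight of the crossing pairs on which $F$ differs from $G$.
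\end{definition}

We set $\omega(x)=2$ for $x\in X$. This convention does not change the weights of pairs. Given a split and vectors $\xi_x,\eta_y\in\Sigma^I$ for $x\in X_1$ and $y\in X_2$, define
$$\Delta(\xi,\eta)=\sum_{x\in X_1,\ v\in S_2}\omega(v)\,[\xi_x(a(v))\ne F(x,v)]+\sum_{u\in S_1,\ y\in X_2}\omega(u)\,[\eta_y(a(u))\ne F(u,y)].$$
The next lemma allows the two sides to choose their vectors independently.

\begin{lemma}[Gluing]\label{lem:glue}
One can compute in polynomial time a map $\varphi:\Sigma^I\times\Sigma^I\to\Sigma$ such that the values
$$A(x,y)=\varphi(\xi_x,\eta_y),\qquad A(x,r_2)=\xi_x(a(r_2)),\qquad A(r_1,y)=\eta_y(a(r_1)),$$
for $x\in X_1$, $y\in X_2$ and $r_i\in R_i$, differ from $F$ on crossing pairs of total weight at most $\Delta(\xi,\eta)$.
\end{lemma}
\begin{proof}
The pairs that meet $R$ are counted in $\Delta$ with their exact weight. Let $e_1$ and $e_2$ be the numbers of pairs of $X_1\times X_2$ counted in the first and second sums. They contribute $2e_1+2e_2$.

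For every vector $\zeta$ occurring among the $\xi_x$, choose uniformly a vertex $x_\zeta\in X_1$ with that vector, and let $\varphi(\zeta,\zeta')=\zeta'(a(x_\zeta))$. Consider $(x,y)\in X_1\times X_2$, and let $x'$ be the vertex chosen for $\xi_x$. Since $\xi_{x'}=\xi_x$, we have $A(x,y)=F(x,y)$ unless one of the equalities
$$\eta_y(a(x'))=F(x',y),\qquad F(x',y)=\xi_{x'}(a(y)),\qquad \xi_x(a(y))=F(x,y)$$
fails. If $x$ is uniform in $X_1$, then so is $x'$. Hence the expected number of pairs of $X_1\times X_2$ with $A\ne F$ is at most $e_2+2e_1$. The best map $\varphi$ does at least as well. It is computed by taking a most frequent value of $F$ for each pair of vectors.
\end{proof}

The \emph{representatives} of a split are drawn as follows. For every label $j$ used in $S_2$, let $\omega_j$ be the total weight of the vertices of $S_2$ labelled $j$, and draw one of them, $q_j$, with probability proportional to $\omega$. For every function $g$ on $S_2$ we then have
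\begin{equation}\label{eq:sample}
\mathbb{E}\sum_j\omega_j\,g(q_j)=\sum_{v\in S_2}\omega(v)\,g(v).
\end{equation}
Draw vertices $p_i\in S_1$ in the same way. The \emph{observed vectors} are $\xi^\circ_x(j)=G(x,q_j)$ and $\eta^\circ_y(i)=G(p_i,y)$. Coordinates of unused labels do not affect $\Delta$ and may be filled arbitrarily. By~\eqref{eq:sample} and its analogue for $S_1$, a mispredicted pair contributes $4$ to $\mathbb{E}\,\Delta(\xi^\circ,\eta^\circ)$ if it lies inside $X$, and its weight otherwise.

\begin{observation}\label{obs:sample}
For a split of cost $c$, we have $\mathbb{E}\,\Delta(\xi^\circ,\eta^\circ)\le4c$.
\end{observation}

\subsection{Computing a split}

Let $W=|\Sigma|^w$ and $L=|\Sigma|^W+W$. Once the representatives have been guessed, finding a cheap split is a directed cut problem.

\begin{lemma}\label{lem:split}
Given a task of potential $\kappa$, one can compute in polynomial time:
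\begin{enumerate}[(i)]
\item if $|X|\ge2$, a split with $R_0=R$, with $|X_1|,|X_2|\ge\gamma|X|$, and of cost $O(\sqrt{\log n})\,\kappa$;
\item if $|R|\ge2$, a split with $R_0=\emptyset$, with $|R_1|,|R_2|\le2|R|/3$, and of cost at most $5\kappa$.
\end{enumerate}
Here we assume $|R|\le7L$, and both splits use $L$ labels.
\end{lemma}
\begin{proof}
Let $S=B=X$ in case (i), and let $S=X\cup R$ and $B=R$ in case (ii). In a decomposition of $G^*$ of width at most $w$, walk down from the root, always to a child containing the most vertices of $B$. We reach a node $t$ with $|B|/3\le|V_t\cap B|\le2|B|/3$. Put $S_1=S\cap V_t$ and $S_2=S\setminus V_t$. By Observation~\ref{obs:rows}, this partition extends to a split with labels $\{1,\dots,W\}$ that predicts the values of $G^*$. Its cost is at most $\kappa$.

By Observation~\ref{obs:sample}, some choice of representatives has $\Delta(\xi^\circ,\eta^\circ)\le4\kappa$. Relabel every $x\in X_1$ by $\xi^\circ_x$ and every $y\in X_2$ by $\eta^\circ_y$, and keep the labels of $R_1\cup R_2$. The values given by Lemma~\ref{lem:glue} depend only on these new labels. We obtain a split with the same partition, with $L$ labels, and of cost at most $5\kappa$.

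The algorithm tries all $n^{2W}$ tuples $(p_1,\dots,p_W,q_1,\dots,q_W)$ and all tables. In case (ii) it also tries all allowed partitions and labellings of $R$. Fix one such choice, reading $G(v,v)$ as a fixed symbol. Every $x\in X$ now has a known label $\xi^\circ_x$ if it goes to $X_1$, and a known label $\eta^\circ_x$ if it goes to $X_2$. For a pair of the task, draw an arc $uv$, with the weight of that pair, if placing $u$ in $S_1$ and $v$ in $S_2$ would mispredict $G(u,v)$. The cost of a partition is exactly the weight of the arcs from $S_1$ to $S_2$. In case (i) we apply Theorem~\ref{thm:acmm}. In case (ii) we compute a minimum directed cut from $R_1$ to $R_2$. We return the cheapest split found.
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
We compute an assignment $A$ for a task $(X,R,\omega)$, starting with $X=V$ and $R=\emptyset$. If $|X|\le1$, we copy the values of $G$. Otherwise we compute a split by Lemma~\ref{lem:split}, of type (i) if $|R|\le6L$ and of type (ii) if not, and we draw its representatives. We recursively compute an assignment $A_1$ for the task on $X_1$ with interface $R_0\cup R_1\cup\{q_j\}_j$. In this task $q_j$ has weight $\omega_j$, and the other weights are unchanged. We compute $A_2$ symmetrically. On non-crossing pairs, $A$ copies $A_1$ or $A_2$. On crossing pairs, $A$ is given by Lemma~\ref{lem:glue} with
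$$\xi_x(j)=A_1(x,q_j),\qquad \eta_y(i)=A_2(p_i,y),$$
unused coordinates being set to a fixed symbol. The output $G'$ is the assignment of the initial task.

After a split of type (i) the interfaces have size at most $7L$. After a split of type (ii) they have size at most $14L/3+L\le6L$. So of two consecutive splits at least one is of type (i), and the recursion has depth $O(\log n)$. The sets $X$ at a given depth are disjoint and the weights are at most $2n$, so the running time is polynomial. The distinct non-empty sets $X$ form a decomposition of depth $O(\log n)$.

\begin{claim}
This decomposition of $G'$ has width at most $|\Sigma|^{7L}$.
\end{claim}
\begin{proofclaim}
Suppose that $x,x'\in X_1$ have the same row, in $A_1$, on the interface of their task. Then $\xi_x=\xi_{x'}$, so in $A$ they have the same row on $R\cup X_2$. The same holds for $X_2$. By induction towards the root, two vertices of a task with the same row on its interface have the same row in $G'$ on all vertices outside its set $X$.
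\end{proofclaim}

\begin{claim}
$\mathbb{E}\,\dist(G,G')=O(\log^{3/2}n)\cdot\dist(G,G^*)$.
\end{claim}
\begin{proofclaim}
Consider a task whose split has cost $c$. The error of $A$ on crossing pairs is at most $c+\Delta(\xi,\eta)$. By the triangle inequality, $\Delta(\xi,\eta)$ is at most $\Delta(\xi^\circ,\eta^\circ)$ plus the errors of $A_1$ and $A_2$ on the pairs $xq_j$ and $p_iy$. Their remaining pairs are the non-crossing pairs. Hence
$$\err(A)\le\err(A_1)+\err(A_2)+c+\Delta(\xi^\circ,\eta^\circ).$$
By Observation~\ref{obs:sample}, $\mathbb{E}\,\dist(G,G')$ is at most five times the expected total cost of all splits.

Let $\kappa_1,\kappa_2$ be the potentials of the two subtasks. Conditionally on the task and its split, \eqref{eq:sample} gives $\mathbb{E}(\kappa_1+\kappa_2)=\kappa$. Indeed, a noisy pair of $X_1\times X_2$ contributes $2$ in expectation to each side, and every other noisy pair keeps its contribution in expectation. So at each depth the expected total potential is at most $4\dist(G,G^*)$. The claim follows from Lemma~\ref{lem:split} and the bound on the depth.
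\end{proofclaim}

By Markov's inequality, the best of $O(\log n)$ runs meets the bound with high probability.
\end{proof}

\section{Aligning a solution with a cut}
\label{sec:cut}

From now on $\C$ is a tame class. Even when $G$ has bounded width, a closest member of $\C$ may have many distinct rows across the cuts of a decomposition of $G$. This prevents dynamic programming. In this section we show how to repair one cut at a small relative cost.

We say that a structure $H$ is \emph{$h$-simple} on a pair $(X,Y)$ of disjoint sets if $X\cup Y$ can be labelled with $h$ labels so that $H(x,y)$, for $x\in X$ and $y\in Y$, depends only on the labels of $x$ and $y$.

\begin{lemma}[Alignment]\label{lem:align}
Fix $\C$ and an integer $g$. Let $0<\delta\le1$, let $G$ be $g$-simple on a partition $(X,Y)$ of $V$, and let $H\in\C$ differ from $G$ on $E$ pairs of $X\times Y$. There is $H'\in\C$ such that:
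\begin{enumerate}[(i)]
\item $H'[X]=H[X]$ and $H'[Y]=H[Y]$;
\item $H'$ is $h$-simple on $(X,Y)$, where $h=((\log n)/\delta)^{O(1)}$;
\item there are at most $\delta E$ pairs on which $H$ agrees with $G$ and $H'$ does not.
\end{enumerate}
\end{lemma}

The lemma is used only in the analysis, so its proof need not be algorithmic. Constants in this section depend on $\C$ and $g$. We first recall a classical fact.

\begin{lemma}[\cite{Pou72}]\label{lem:basis}
There is $s\ge1$ such that a structure belongs to $\C$ whenever all its induced substructures on at most $s$ vertices do.
\end{lemma}
\begin{proof}
In each minimal structure $O\notin\C$, delete a vertex $v$ and label every other vertex $u$ by $O(v,u)$ and the colour of $v$. An embedding between two of the resulting labelled members of $\C$ extends to the deleted vertices. So non-isomorphic minimal structures give an antichain, which must be finite.
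\end{proof}

\subsection{Linked decompositions}

Fix $H\in\C$. For disjoint $A,B\subseteq V$, let $\rho(A,B)$ be the sum over $\sigma\in\Sigma$ of the ranks, over $\mathbb{F}_2$, of the matrices $([H(a,b)=\sigma])_{a\in A,b\in B}$. It is non-decreasing in both arguments, and the vertices of $A$ have at most $2^{\rho(A,B)}$ rows on $B$. The \emph{cut-rank} $\rho(A)=\rho(A,V\setminus A)$ is symmetric. It is submodular by the submodular inequality for ranks of submatrices (see~\cite{OS06}). If $\C\subseteq\mathcal{W}_w$, then $\rho$ has branch-width at most $r_0=|\Sigma|w$.

Geelen, Gerards and Whittle~\cite{GGW02} proved that every integer-valued symmetric submodular function has a \emph{linked} branch-decomposition of optimal width. We root such a decomposition at a leaf $v_0$. This gives a rooted binary tree with leaf set $V\setminus\{v_0\}$. We identify its nodes with their leaf sets and call them \emph{clusters}. Every cluster has cut-rank at most $r_0$, and being linked means that for all clusters $A\subseteq B$,
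\begin{equation}\label{eq:linked}
\min\{\rho(Z): A\subseteq Z\subseteq B\}=\min\{\rho(D): D\text{ is a cluster},\ A\subseteq D\subseteq B\}.
\end{equation}

\begin{definition}[Tight pair]
A pair $(A,B)$ of clusters with $A\subseteq B$ is \emph{tight} if $\rho(A)=\rho(B)=\rho(A,V\setminus B)$.
\end{definition}

\begin{observation}\label{obs:tight}
Let $(A,B)$ be tight and let $r=\rho(A)$.
\begin{enumerate}[(i)]
\item Two vertices of $A$ with the same row on $V\setminus B$ have the same row on $V\setminus A$.
\item Two vertices of $V\setminus B$ with the same row on $A$ have the same row on $B$.
\item All clusters between $A$ and $B$ have cut-rank at least $r$, and any two of them of cut-rank $r$ form a tight pair.
\end{enumerate}
\end{observation}
\begin{proof}
Since $\rho(A,V\setminus B)=\rho(A,V\setminus A)$, the ranks are equal for each $\sigma$. So on the rows $A$, the columns of $V\setminus B$ span those of $V\setminus A$. This gives (i), and (ii) is symmetric. Item (iii) follows from the monotonicity of $\rho(\cdot,\cdot)$.
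\end{proof}

Apart from Lemma~\ref{lem:basis}, the next lemma is our only use of well-quasi-ordering. A similar argument bounds the witnesses of well-linked sets in~\cite{DMT26}.

\begin{lemma}\label{lem:witness}
There is a constant $p$ with the following property. Let $A\subseteq B$ be clusters such that all clusters $D$ with $A\subseteq D\subseteq B$ have $\rho(D)\ge r$. There is a set $U$ of at most $p$ vertices such that any clusters $A\subseteq A'\subseteq B'\subseteq B$ with $\rho(A')=\rho(B')=r$ and $(B'\setminus A')\cap U=\emptyset$ form a tight pair $(A',B')$.
\end{lemma}
\begin{proof}
Label the vertices of $A$, $B\setminus A$ and $V\setminus B$ by $1$, $2$ and $3$ respectively. Call a structure with such labels \emph{$r$-linked} if every set that contains all its vertices labelled $1$ and none labelled $3$ has cut-rank at least $r$ in that structure. By~\eqref{eq:linked}, $H$ is $r$-linked. Let $U$ be inclusion-minimal such that $H[U]$ is $r$-linked. For each $r\le r_0$, the minimal $r$-linked labelled members of $\C$ form an antichain up to isomorphism. So their size is bounded by a constant $p$. If $U$ misses $B'\setminus A'$, then
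$$r\le\rho(U\cap A',U\setminus B')\le\rho(A',V\setminus B')\le\rho(A')=r,$$
and the pair is tight.
\end{proof}

\subsection{Packing full subsets}

Fix a labelling $\lambda$ of $V$ with $2g$ labels and a real number $\theta>0$. Let $Z\subseteq V$. Two vertices of $Z$ are \emph{$Z$-equivalent} if they have the same label and the same row, in $H$, on $V\setminus Z$. This defines the \emph{classes} of $Z$. A \emph{pattern} of $Z$ is a non-empty induced substructure of $H[Z]$ on at most $s$ vertices, taken up to isomorphisms that send every vertex to a $Z$-equivalent one. An ordered pair $(\alpha,\beta)$ of classes is \emph{heavy} if $|\alpha||\beta|>\theta$. Let $\nu(Z)$ be the number of patterns plus the number of heavy pairs of $Z$.

A set $Z'\subseteq Z$ is \emph{plain} in $Z$ if any two $Z$-equivalent vertices of $Z'$ are $Z'$-equivalent. The converse implication always holds. So the classes of a plain set are the non-empty traces of the classes of $Z$, and its patterns and heavy pairs inject into those of $Z$. In particular $\nu(Z')\le\nu(Z)$.

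\begin{definition}[Full subset]
A set $Z'\subseteq Z$ is \emph{full} in $Z$ if it is plain and $\nu(Z')=\nu(Z)$. In that case every pattern of $Z$ has a copy in $Z'$, and $|\alpha\cap Z'||\beta\cap Z'|>\theta$ for every heavy pair $(\alpha,\beta)$ of $Z$.
\end{definition}

Let $A=A_0\subset A_1\subset\dots\subset A_l=B$, with $l\ge1$, be clusters, each a child of the next. They define a \emph{segment}, with vertex set $B\setminus A$. It is the disjoint union of its \emph{hanging clusters} $A_i\setminus A_{i-1}$. A \emph{cell} is a cluster, a segment, or $\{v_0\}$. A segment with $l=1$ is always treated as the cluster $B\setminus A$. A cell has at most $m=2g\cdot4^{r_0}$ classes. Hence every cell satisfies $1\le\nu(Z)\le\nu_0$, for a constant $\nu_0$ that does not depend on $\theta$.

Suppose that every set $Z$ is given a positive integer $K(Z)$. A cell $Z$ is \emph{final} if it is a single vertex, or if it contains $K(Z)$ pairwise disjoint full subsets. We start from the partition $\{\{v_0\},V\setminus\{v_0\}\}$ and refine it in \emph{rounds}. In each round, every non-final cell is partitioned into cells.

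\begin{lemma}[Packing]\label{lem:packing}
There are constants $c$ and $d$, independent of $\theta$ and $K$, such that the rounds can be carried out with the following two properties: every non-final cell $Z$ is partitioned into at most $c\,K(Z)$ cells, and all cells are final after $d$ rounds.
\end{lemma}
\begin{proof}
We first describe how to partition a non-final segment $Z=B\setminus A$. Its \emph{level} $r$ is the least cut-rank of $A_0,\dots,A_l$, and the clusters attaining it are \emph{low}. The segment is \emph{tight} if $(A,B)$ is. A \emph{gap} is a subsegment with no low cluster strictly between its two ends. By removing its first and last hanging clusters, we break a gap into at most two hanging clusters and at most one segment of level greater than $r$. Every gap produced below is broken in this way.

\begin{itemize}
\item \emph{$Z$ is not tight.} The low clusters cut $Z$ into gaps. Apply Lemma~\ref{lem:witness} to the smallest and largest low clusters. Set aside the gaps that meet $U$, and the at most two extreme gaps that have an end which is not low. Each maximal run of the remaining gaps is a tight segment of level $r$. We obtain at most $p+2$ gaps and $p+1$ tight segments, hence at most $4p+7$ cells.

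\item \emph{$Z$ is tight.} By Observation~\ref{obs:tight}(iii), $A$ and $B$ are low, and every subsegment $B'\setminus A'$ with low ends is tight. It is also plain in $Z$, by item (i) applied to $(B',B)$ and item (ii) applied to $(A,A')$. Starting from $A$, we repeatedly cut off the shortest initial subsegment with low ends that is full in $Z$. As $Z$ is not final, this happens fewer than $K(Z)$ times. From each piece cut off, we separate the gap between its last two low clusters. What remains of each piece, and what remains of $Z$, is either empty or a tight segment of level $r$ with a smaller value of $\nu$. We obtain at most $4K(Z)$ cells.
\end{itemize}

In each round, the level of a segment increases, or it stays the same while the segment becomes tight, or it stays the same while the segment remains tight and $\nu$ decreases. So after at most $d_1=(r_0+1)(\nu_0+2)$ rounds, every non-final cell that comes from a segment has been reduced to one of the hanging clusters of that segment.

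Now let $B$ be a non-final cluster. Let $\mathcal{U}(B)$ be the set of clusters $D\subseteq B$ such that every cluster $D'$ with $D\subseteq D'\subseteq B$ has $\rho(D')\ge\rho(B)$. Let $\mathcal{T}(B)$ be the set of members of $\mathcal{U}(B)$ that contain a member of $\mathcal{U}(B)$ which is full in $B$. Since $B$ is full in itself, $\mathcal{T}(B)$ is a subtree rooted at $B$. Its leaves are disjoint and full, so there are fewer than $K(B)$ of them. By deleting the edges just below its branching nodes, we cut it into fewer than $2K(B)$ paths. We partition $B$ into the segments defined by the paths with at least one edge, and the leaves of $\mathcal{T}(B)$. We then replace every such leaf that is not a single vertex by its two children. This gives at most $4K(B)$ cells, so we may take $c=4p+7$.

Call a cluster a \emph{successor} of $B$ if it is not in $\mathcal{T}(B)$ but its parent is. The clusters just produced are single vertices or successors of $B$, and the hanging clusters of the segments just produced are successors of $B$. So each step from a cluster to a successor takes at most $d_1+1$ rounds, and the next claim completes the proof.

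\begin{claim}
A sequence $B_1,B_2,\dots$ of non-final clusters, each a successor of the previous one, has bounded length.
\end{claim}
\begin{proofclaim}
Consider an interval of the sequence in which all cut-ranks are at least $r$, and let $i_1<\dots<i_q$ be the indices in it with $\rho(B_i)=r$. Every cluster $D$ with $B_{i+1}\subsetneq D\subseteq B_i$ has $\rho(D)\ge\rho(B_i)$. Hence all clusters between $B_{i_q}$ and $B_{i_1}$ have cut-rank at least $r$.

Let $i<j$ be consecutive among $i_1,\dots,i_q$. Both $B_{i+1}$ and $B_j$ belong to $\mathcal{U}(B_i)$, and $B_j\subseteq B_{i+1}$. As $B_{i+1}\notin\mathcal{T}(B_i)$, the set $B_j$ is not full in $B_i$. If $(B_j,B_i)$ is tight, then $B_j$ is plain in $B_i$ by Observation~\ref{obs:tight}(i), and so $\nu(B_j)<\nu(B_i)$. The sets $B_i\setminus B_j$ are pairwise disjoint, so by Lemma~\ref{lem:witness} at most $p$ of these pairs are not tight. Therefore $q\le q_0$, where $q_0=(p+1)\nu_0$.

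Thus in every interval of the sequence the least cut-rank occurs at most $q_0$ times. Its occurrences cut the interval into at most $q_0+1$ intervals with larger cut-ranks. By induction on the number of possible values, the sequence has length less than $(q_0+1)^{r_0+1}$.
\end{proofclaim}
\end{proof}

\subsection{Rearranging the final cells}

\begin{proof}[Proof of Lemma~\ref{lem:align}]
If $E=0$, take $H'=H$. Otherwise let $\lambda(v)$ record the side of $v$ and its label in a labelling that shows $G$ to be $g$-simple. Let $E(Z)$ be the number of pairs of $(X\cap Z)\times(Y\cap Z)$ on which $G$ and $H$ differ. We apply Lemma~\ref{lem:packing} with
$$\ell=(1+\lfloor\log n\rfloor)^m,\quad M=\bigl(2m^2(5c\ell)^d/\delta\bigr)^{2^d},\quad\theta=E/M,\quad K(Z)=\ell\,\bigl\lceil2+\sqrt{2E(Z)/\theta}\,\bigr\rceil.$$

\begin{claim}\label{cl:count}
The final partition has at most $\delta M/m^2$ cells.
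\end{claim}
\begin{proofclaim}
Let $N_i$ be the number of cells after $i$ rounds, so that $N_0=2$. Over the cells of a partition, the numbers $E(Z)/\theta$ sum to at most $M$. By the Cauchy--Schwarz inequality,
$$N_{i+1}\le c\ell\bigl(3N_i+\sqrt{2MN_i}\bigr).$$
By induction $N_i\le2(5c\ell)^iM^{1-2^{-i}}$, and for $i=d$ this bound equals $\delta M/m^2$.
\end{proofclaim}

Let $Z$ be a final cell with more than one vertex. Let $Z_1,Z_2$ be disjoint full subsets of $Z$, and let $\alpha\subseteq X$ and $\beta\subseteq Y$ be classes of $Z$. Then $\alpha\cap Z_1$ is a class of $Z_1$ and $\beta\cap Z_2$ is a class of $Z_2$. So $H$ takes a single value $\psi(\alpha,\beta)$ on the non-empty set $(\alpha\cap Z_1)\times(\beta\cap Z_2)$. By the choice of $\lambda$, the structure $G$ is constant on $\alpha\times\beta$.

\begin{claim}\label{cl:right}
One can choose $(Z_1,Z_2)$ so that $\psi(\alpha,\beta)$ is the value of $G$ on $\alpha\times\beta$, for every heavy pair with $\alpha\subseteq X$ and $\beta\subseteq Y$.
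\end{claim}
\begin{proofclaim}
Group the $K(Z)$ disjoint full subsets $Z'$ according to the vector $(\lfloor\log|\alpha\cap Z'|\rfloor)_\alpha$. There are at most $\ell$ groups, so one of them has $q\ge2+\sqrt{2E(Z)/\theta}$ members. Suppose that an ordered pair $(Z_1,Z_2)$ of distinct members of this group fails for a heavy pair $(\alpha,\beta)$. Then $G$ and $H$ differ on all of $(\alpha\cap Z_1)\times(\beta\cap Z_2)$, and
$$|\alpha\cap Z_1||\beta\cap Z_2|\ge|\alpha\cap Z_1||\beta\cap Z_1|/2>\theta/2.$$
For different ordered pairs $(Z_1,Z_2)$, these subsets of $X\times Y$ are disjoint. If all ordered pairs failed, we would have $E(Z)>q(q-1)\theta/2\ge E(Z)$, a contradiction.
\end{proofclaim}

We make this choice in every final cell $Z$ with more than one vertex. For all classes $\alpha\subseteq X$ and $\beta\subseteq Y$ of $Z$, we let $H'$ take the value $\psi(\alpha,\beta)$ on $\alpha\times\beta$. Elsewhere $H'$ equals $H$. Item (i) holds by construction.

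The structure $H$ is constant between two classes of different cells. So $H'(x,y)$, for $x\in X$ and $y\in Y$, depends only on the cells and classes of $x$ and $y$. By Claim~\ref{cl:count} there are at most $M$ classes in all, which proves (ii). By Claim~\ref{cl:right}, a new disagreement with $G$ lies in a non-heavy pair of classes of one cell. There are at most $(\delta M/m^2)\cdot m^2\theta=\delta E$ such disagreements, which proves (iii).

\begin{claim}
$H'\in\C$.
\end{claim}
\begin{proofclaim}
Let $U\subseteq V$ have at most $s$ vertices. We embed $H'[U]$ into $H$, cell by cell. A vertex that forms a cell by itself is mapped to itself. In any other cell $Z$, we map $U\cap Z\cap X$ onto a copy of its pattern in $Z_1$, and $U\cap Z\cap Y$ onto a copy of its pattern in $Z_2$. This map is injective and keeps every vertex in its class, so it preserves the values between different cells. Inside a cell, it preserves the values within $X$ and within $Y$ by the definition of a pattern, and the values between $X$ and $Y$ by the definition of $\psi$. Hence $H'[U]\in\C$, and Lemma~\ref{lem:basis} applies.
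\end{proofclaim}
\end{proof}

\section{Approximation algorithms for \textsc{$\C$-Editing}}
\label{sec:algo}

Let $T$ be a decomposition of a structure $G$, of constant width $w$ and of depth $D=O(\log n)$. We denote by $t_1,t_2$ the children of an internal node $t$. We assume that $\C$ has a member on the coloured set $V$. If it has none, the algorithm below detects this.

\begin{definition}[Flat structure]
A structure $H$ on $V$ is \emph{$h$-flat} if it is $h$-simple on $(V_{t_1},V_{t_2})$ for every internal node $t$ of $T$.
\end{definition}

\begin{lemma}\label{lem:flat}
For $0<\epsilon\le1$, there is an $h$-flat structure $H\in\C$ with $\dist(G,H)\le(1+\epsilon)\dist(G,\C)$, where $h=((\log n)/\epsilon)^{O(1)}$.
\end{lemma}
\begin{proof}
Start from a member of $\C$ closest to $G$, and visit the internal nodes of $T$ so that every node comes after its descendants. At node $t$, apply Lemma~\ref{lem:align} to the current structure, with $X=V_{t_1}$ and $\delta=\epsilon/(4D)$. By Observation~\ref{obs:rows} we can take $g=|\Sigma|^w$. The structure becomes $h$-simple on $(V_{t_1},V_{t_2})$. Every later set $X$ contains $V_t$ or is disjoint from it, so the pairs inside $V_t$ are never changed again. The last structure is therefore $h$-flat.

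Let $P$ be the set of pairs on which at least one of the successive structures differs from $G$. Each pair has exactly one end in at most $2D$ of the sets $X$. So the values of $E$ over all steps sum to at most $2D|P|$. By Lemma~\ref{lem:align}(iii), $|P|\le\dist(G,\C)+2D\delta|P|$. This gives $|P|\le\dist(G,\C)/(1-\epsilon/2)\le(1+\epsilon)\dist(G,\C)$.
\end{proof}

The labellings used at different nodes of a flat structure are unrelated, so a vertex can carry any of $h^D$ combinations of labels. We can still test membership in $\C$, because a small obstruction is split by only a few nodes of $T$.

\begin{lemma}\label{lem:dp}
An $h$-flat member of $\C$ closest to $G$, if there is one, can be computed in time $2^{(h\log n)^{O(1)}}$.
\end{lemma}
\begin{proof}
An $h$-flat structure is specified by a labelling $a_u:V_u\to\{1,\dots,h\}$ and a table $f_u:\{1,\dots,h\}^2\to\Sigma$ for every internal node $u$. A \emph{partial solution} at a node $t$ fixes all the labels of the vertices of $V_t$, including those for ancestors of $t$, and the tables in the subtree of $t$. It determines a structure $H_t$ on $V_t$, and its \emph{cost} is $\dist(G[V_t],H_t)$. Its \emph{trace} records:
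\begin{enumerate}[(a)]
\item for every proper ancestor $u$ of $t$, every label $i$, and each of the at most $w$ rows of $V_t$ on $V\setminus V_t$ in $G$, the number of vertices $v\in V_t$ that have this row and satisfy $a_u(v)=i$;
\item for every set $J$ of fewer than $s$ proper ancestors of $t$, the isomorphism types of the substructures $H_t[U]$ with $|U|+|J|\le s$, where each vertex $v$ is labelled by $(a_u(v))_{u\in J}$.
\end{enumerate}
There are at most $(n+1)^{Dhw}\cdot2^{(Dh)^{O(s^2)}}$ traces.

A partial solution at an internal node $t$ consists of partial solutions at $t_1$ and $t_2$ and a table $f_t$. The counts (a) of the children, together with $f_t$, determine the counts at $t$ and the cost of the pairs of $V_{t_1}\times V_{t_2}$. For (b), a set $U$ contained in one child is already recorded there for the same $J$. If $U$ meets both children, then each of its two parts has at most $|U|-1$ vertices and is recorded for $J\cup\{t\}$. The table $f_t$ gives the values between the two parts. So the trace and the additional cost at $t$ depend only on $f_t$ and on the traces of the children.

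We keep a cheapest partial solution for each trace at each node. At a leaf we enumerate the at most $h^D$ partial solutions. At an internal node we enumerate the pairs of traces and the $|\Sigma|^{h^2}$ tables. At the root, by Lemma~\ref{lem:basis}, item (b) with $J=\emptyset$ decides whether the structure belongs to $\C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Since $\dist(G,\mathcal{W}_w)=0$, Theorem~\ref{thm:width} returns a decomposition of $G$ itself, of constant width and logarithmic depth. We then apply Lemma~\ref{lem:dp} with the value of $h$ given by Lemma~\ref{lem:flat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $w$ with $\C\subseteq\mathcal{W}_w$, and let $k=\dist(G,\C)$. Theorem~\ref{thm:width} gives a structure $G'$ of constant width with $\dist(G,G')\le\mu k$, where $\mu=O(\log^{3/2}n)$. Hence $\dist(G',\C)\le(\mu+1)k$. Theorem~\ref{thm:scheme} with $\epsilon=1$ gives $H\in\C$ with $\dist(G',H)\le2(\mu+1)k$. It follows that $\dist(G,H)\le(3\mu+2)k$.
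\end{proof}

\section{Inapproximability for a class of bounded clique-width}
\label{sec:hard}

We consider oriented graphs with five colours: \emph{link}, \emph{item}, \emph{peg}, \emph{wall} and \emph{end}. The vertices that are not links are \emph{points}. Points are of two \emph{kinds}, items and non-items. A point $u$ is \emph{tied} to a point $v$ if there is a link $z$ with arcs $uz$ and $zv$.

\begin{definition}
The class $\mathcal{B}$ is defined by the following conditions.
\begin{enumerate}[(1)]
\item The points induce a transitive tournament, which defines an order $<$. No end has points on both sides of it.
\item Links are pairwise non-adjacent, and each has at most one in-neighbour and at most one out-neighbour.
\item If $u$ is tied to $v$, then $u<v$ and they are of the same kind. If they are items, then no item and no wall lies between them. Otherwise at most one point lies between them, and it must be an item.
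\end{enumerate}
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The conditions are hereditary, and every violation is witnessed by at most five vertices.

\begin{claim}
Every member of $\mathcal{B}$ has width at most $5$.
\end{claim}
\begin{proofclaim}
List the isolated links first, then the points in increasing order, and insert every other link after its last neighbour and before the next point. Use the decomposition whose sets are the prefixes of this list and the singletons. Let $P$ be a prefix. Its links have no neighbour outside $P$, and its points have arcs to all points outside $P$. By (3), tied points are consecutive among the points of their kind. So a point of $P$ adjacent to a link outside $P$ is the last item of $P$, the last non-item of $P$, or the predecessor within its kind of the last point of $P$. This leaves at most five rows.
\end{proofclaim}

We reduce from \textsc{Bin Packing}, which is NP-hard when numbers are written in unary~\cite{GJ79}. We are given objects of sizes $a_1,\dots,a_l$ and $b$ bins of capacity $B$. Create a chain of points $t_0,\dots,t_{bB}$, in which $t_0$ and $t_{bB}$ are ends, the points $t_{jB}$ with $0<j<b$ are walls, and the others are pegs. For each object $i$, create a chain of $a_i$ items. Let $m$ be the number of points, and put an arbitrary tournament on them. Tie every point to the next one in its chain by $q$ private links. The resulting digraph $G$ has $n\le2mq$ vertices.

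Suppose that the objects fit in the bins. Bin $j$ corresponds to the $B$ spaces between consecutive points of $t_{(j-1)B},\dots,t_{jB}$. Place the items of each object in consecutive spaces of its bin, one item per space. Reorienting the tournament according to this order gives a member of $\mathcal{B}$. Hence $\dist(G,\mathcal{B})\le m^2$.

Conversely, suppose that $H\in\mathcal{B}$ satisfies $\dist(G,H)<q$. Every tie of $G$ is given by $q$ paths with no pair in common, so it survives in $H$. By (3) we have $t_0<\dots<t_{bB}$, with at most one item in each space. By (1) all items lie between $t_0$ and $t_{bB}$. By (3) again, no chain of items crosses a wall. So the objects fit in the bins.

For $0<\epsilon<1$, choose $q$ polynomial in $m$ with $q^\epsilon>2m^3$. Then $n^{1-\epsilon}m^2<q$, and an $n^{1-\epsilon}$-approximation decides \textsc{Bin Packing}.
\end{proof}

\section{Conclusion}

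We have shown that a purely order-theoretic condition on a hereditary class of graphs gives a polylogarithmic approximation for its editing problem. We have also shown that a decomposition of bounded clique-width can be recovered in polynomial time from an input with adversarial noise. By Theorem~\ref{thm:hard}, Theorem~\ref{thm:main} does not extend to all classes of structures of bounded width with finitely many obstructions, unless NP has randomized quasi-polynomial algorithms. Under the same assumption, the APX-hardness of \textsc{Cluster Editing} shows that Theorem~\ref{thm:scheme} does not extend to arbitrary inputs.

Several questions remain open. We do not know whether the algorithm of Theorem~\ref{thm:main} can be made polynomial, nor whether its ratio can be made constant. By Theorem~\ref{thm:scheme}, a constant ratio in Theorem~\ref{thm:width} would give a constant ratio for all tame classes at once. Our reduction to directed cuts uses arity two, so the rooted triplet and betweenness problems of~\cite{PPT} are not covered. Finally, our meta-theorem concerns approximation, while the one asked for in~\cite{PPT} concerns kernels. It is natural to ask whether every tame class also admits a linear vertex-kernel.

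\end{document}
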